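\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Boundary regularity for the Boltzmann equation]{Boundary regularity estimates for the non-cutoff Boltzmann equation with specular reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded solutions of the Boltzmann equation without angular cutoff, in a smooth bounded domain with specular reflection, are H\"older continuous up to the boundary as long as their mass, energy, and entropy densities are under control.
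For hard and moderately soft potentials, the estimate depends on the solution only through these macroscopic bounds.
This confirms, for specular reflection, a prediction of Ouyang and Silvestre.

The estimate includes the grazing set, holds for every order $s\in(0,1)$ of the angular singularity, and requires no convexity of the domain.
When $s<\frac12$ the curvature of the wall is supercritical, and the proof rests on a blow-up argument in which the number of reflections may tend to infinity.

The result follows from an estimate for linear nonlocal kinetic equations with measurable kernels.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the regularity of a rarefied gas next to a perfectly reflecting wall.
The density $f\geq0$ of the gas solves
\begin{equation}\label{boltz}
\left\{\begin{array}{rcll}
\partial_tf+v\cdot\nabla_xf&=&Q(f,f)&\textrm{in }(0,T_*)\times\Omega\times\R^n\\
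f(t,x,v)&=&f(t,x,\cR_xv)&\textrm{on }(0,T_*)\times\partial\Omega\times\R^n.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^n$, $n\geq2$, is a bounded domain with inward unit normal $\nu$, and $\cR_xv=v-2(v\cdot\nu(x))\nu(x)$.
The collision operator is
\[Q(f,f)=\int_{\R^n}\int_{S^{n-1}}\bigl(f(v')f(v_*')-f(v)f(v_*)\bigr)|v-v_*|^\gamma b(\cos\theta)\,d\sigma\,dv_*,\]
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$ and $\theta$ is the angle between $\sigma$ and $v-v_*$.
We assume
\begin{equation}\label{cross}
\begin{gathered}
b(\cos\theta)\asymp|\sin(\theta/2)|^{-(n-1)-2s},\\
s\in(0,1),\qquad\gamma\in(-n,1],\qquad\gamma+2s\leq2.
\end{gathered}
\end{equation}

The conditional regularity problem asks what can be said about solutions that satisfy, for all $(t,x)$,
\begin{equation}\label{hydro}
0<m_0\leq\int f\,dv\leq M_0,\qquad\int f|v|^2dv\leq E_0,\qquad\int f\log f\,dv\leq H_0.
\end{equation}
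Under this assumption one knows that:
\begin{itemize}
\item[(i)] Away from the boundary, bounded solutions are H\"older continuous \cite{IS20}. On the torus, for hard and moderately soft potentials, rapidly decaying solutions satisfy $C^\infty$ estimates \cite{IS22}.
\item[(ii)] In a domain, if $\gamma+2s>0$, weak solutions are bounded up to the boundary \cite{OS}. If also $\gamma+2s\leq1$, suitable weak solutions have some polynomial decay in $v$ \cite{IL}.
\end{itemize}
More is known when $Q$ is replaced by a second order elliptic operator in $v$:
\begin{itemize}
\item[(iii)] Solutions of kinetic Fokker--Planck equations with measurable coefficients are H\"older continuous up to the boundary \cite{Sil22,Zhu}. For smoother coefficients, the optimal regularity was found in \cite{RW,KW1,KW2}.
\end{itemize}

In view of (iii), Ouyang and Silvestre \cite[Section 1.2]{OS} predicted that the conditional estimates for the Boltzmann equation should reach the boundary, at least at the level of H\"older continuity.
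We prove that this is so for specular reflection.

\subsection{The Boltzmann equation}

Weak solutions are understood as in Definition~\ref{def-weak} below, with $Q$ written in the form \eqref{carleman}.

\begin{thm}\label{thm-boltz}
Assume \eqref{cross}, and let $\Omega$ be any bounded $C^\infty$ domain.
Let $f\geq0$ be a bounded weak solution of \eqref{boltz} satisfying \eqref{hydro}.
Then, for every $R\geq1$ and $t_*\in(0,T_*)$,
\[\|f\|_{C^\alpha((t_*,T_*)\times\overline\Omega\times B_R)}\leq C.\]
The constants $\alpha>0$ and $C$ depend only on $n$, the collision kernel, $\Omega$, $R$, $t_*$, $\|f\|_{L^\infty}$, and the constants in \eqref{hydro}.
\end{thm}

The constants do not depend on $T_*$.
Combining the theorem with (ii), we get an estimate in terms of macroscopic quantities alone.

\begin{cor}\label{cor-boltz}
Assume \eqref{cross} and $\gamma+2s>0$, and let $\Omega$ be any bounded $C^\infty$ domain.
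Let $f$ be a weak solution of \eqref{boltz} in the sense of \cite{OS}, not necessarily bounded, satisfying \eqref{hydro}.
Then the estimate of Theorem~\ref{thm-boltz} holds, with $\alpha$ and $C$ depending only on $n$, the collision kernel, $\Omega$, $R$, $t_*$, and the constants in \eqref{hydro}.
\end{cor}

We are not aware of any earlier modulus of continuity at the grazing set $\{x\in\partial\Omega,\ v\cdot\nu=0\}$ for \eqref{boltz}--\eqref{cross} with a curved wall, even in a ball.
With angular cutoff, continuity away from the grazing set was proved by Guo \cite{Guo} in analytic strictly convex domains, and $C^{1/2}$ regularity by An and Lee \cite{AL} outside a uniformly convex obstacle.
Those results use precise information on the billiard flow.
In a general $C^\infty$ domain this flow is not even uniquely defined at grazing points; see \cite[Section 24.3]{Hor85}.

The exponent $\alpha$ comes from a compactness argument, and we make no claim about its optimal value.
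The other boundary conditions considered in \cite{OS} are not treated here.

\subsection{Linear equations with measurable kernels}

Write $Y=\partial_t+v\cdot\nabla_x$ and $V=B_{R+1}$.
We deduce Theorem~\ref{thm-boltz} from an estimate for
\begin{equation}\label{pb}
\left\{\begin{array}{rcll}
Yf&=&\cL f+g&\textrm{in }(0,T_*)\times\Omega\times V\\
f&=&f\circ\cR&\textrm{on }(0,T_*)\times\partial\Omega\times V,
\end{array}\right.
\end{equation}
where $\cR(t,x,v)=(t,x,\cR_xv)$ and
\[\cL f(t,x,v)={\rm p.v.}\int_{\R^n}\bigl(f(t,x,v+h)-f(t,x,v)\bigr)K(t,x,v,h)\,dh.\]
The kernel $K\geq0$ is measurable and satisfies the following conditions for a.e.\ $(t,x)$.
\begin{itemize}
\item[(K1)] For $v\in V$, $K$ is even in $h$, and $\int_{|h|>r}K\,dh\leq\Lambda r^{-2s}$ for all $r>0$.
\item[(K2)] For $v\in V$ there is a symmetric set $\Xi(t,x,v)\subset S^{n-1}$, of measure at least $\lambda$, such that $K\geq\lambda|h|^{-n-2s}$ whenever $h/|h|\in\Xi(t,x,v)$.
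\item[(K3)] The form $\cE(a,b)=-\int b\,\cL a\,dv$ satisfies, for all $a,b\in C^2_c(V)$,
\[|\cE(a,b)|\leq\Lambda\|a\|_{H^s}\|b\|_{H^s},\qquad\cE(a,a)\geq\lambda\|a\|_{\dot H^s}^2-\Lambda\|a\|_{L^2}^2.\]
\end{itemize}

\begin{thm}\label{thm-lin}
Let $s\in(0,1)$, let $K$ satisfy {\rm(K1)--(K3)}, and let $\Omega$ be any bounded $C^\infty$ domain.
Let $f$ be a weak solution of \eqref{pb}.
Then, for every $t_*\in(0,T_*)$,
\[\|f\|_{C^\alpha((t_*,T_*)\times\overline\Omega\times B_R)}\leq C\bigl(\|f\|_{L^\infty((0,T_*)\times\Omega\times\R^n)}+\|g\|_{L^\infty((0,T_*)\times\Omega\times V)}\bigr).\]
The exponent $\alpha>0$ depends only on $n$, $s$, $\lambda$, $\Lambda$, $R$, and $\Omega$. The constant $C$ depends also on $t_*$.
\end{thm}

This seems to be new even for $\cL=-(-\Delta_v)^s$.

The usual treatment of specular reflection is to flatten the boundary and extend the solution by symmetry \cite{GHJO,Sil22,Zhu}.
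The curvature then appears as a bounded, discontinuous drift in $v$, which is of lower order for a second order equation.
Here it need not be.
In a time $T\ll1$, collisions change the velocity by $T^{1/2s}$, whereas the wall deflects a grazing particle by $T$.
So the wall dominates when $s<\frac12$.
For inverse power laws in $\R^3$ one has $\gamma=1-4s$, and $s<\frac12$ is exactly the range $\gamma+2s>0$ of hard and moderately soft potentials.

Our proof shares its use of barriers and blow-up with the scheme by which Ros-Oton and Serra \cite{RS} studied nonlocal elliptic equations in $C^1$ and $C^{1,\alpha}$ domains.
They build barriers from a regularized distance, compare it with an exact solution of a frozen model, and absorb the error by changing an exponent.
They then blow up a sequence of solutions, with varying operators and domains, and classify the limit.

In our setting the frozen model is a ball bouncing on a floor under a gravity $k(t)$, the normal curvature of the wall along a geodesic.
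The regularized distance is built from the energy of the ball.
In the blow-up, the frequency of the bounces may tend to infinity.
The main new ingredient is a hypoelliptic estimate which is uniform in this frequency (Proposition~\ref{prop-compact}).
A pigeonhole argument on the Taylor coefficients of the curvature then shows that some model is valid on a fixed proportion of all scales.
This is how we avoid any assumption on the order of contact between lines and $\partial\Omega$.

Several other ideas are borrowed.
The energy of the bouncing ball, and the distinction between gliding and diffractive rays, come from \cite{MS,Hor85}; see also the velocity lemma in \cite{Guo}.
Truncation by barriers and the positive cross term in the energy identity are from \cite{CCV}.
The study of a limiting characteristic function follows \cite{GIMV,IS20}, and Lemma~\ref{lem-hypo} is an $L^1$ form of the commutator argument of \cite{Hor67,Bou}.

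\vspace{2mm}

Section~\ref{sec-weak} contains the basic facts on weak solutions.
The barriers are built in Section~\ref{sec-barriers}, and the uniform hypoelliptic estimate is proved in Section~\ref{sec-compact}.
The blow-up is carried out in Section~\ref{sec-tubes}.
Section~\ref{sec-domains} completes the proofs of the results above.

\section{Weak solutions}\label{sec-weak}

A constant is \emph{structural} if it depends only on $n$, $s$, $\lambda$, $\Lambda$, $R$, and $\Omega$.
We denote by $d$ the signed distance to $\partial\Omega$, positive in $\Omega$, so that $\nu=\nabla d$.
We write $\Sigma=(0,T_*)\times\partial\Omega\times V$, and $\Sigma_-=\Sigma\cap\{v\cdot\nu>0\}$ for its incoming part.
Suprema and oscillations are essential ones, taken over the part of a set where the function is defined.

By (K1), for $v\in V$ and $r>0$,
\begin{equation}\label{L-smooth}
|\cL\phi|\leq Cr^{-2s}\bigl(\|\phi\|_{L^\infty}+r^2\|D^2_v\phi\|_{L^\infty}\bigr).
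\end{equation}
By (K3), $\cE$ extends to $H^s$ functions with compact support in $V$.
Let $b$ be such a function, and let $a\in H^s_{\rm loc}(V)$ satisfy $|a|\leq C(1+|v|)^s$ in $\R^n$.
We set
\[\langle\cL a,b\rangle=-\cE(\chi a,b)+\iint\bigl((1-\chi)a\bigr)(v+h)\,b(v)K\,dh\,dv,\]
where $\chi\in C^\infty_c(V;[0,1])$ equals $1$ near the support of $b$.
This does not depend on $\chi$, and it equals $\int b\,\cL a$ if $a$ is $C^2$ near the support of $b$.

\begin{defi}\label{def-weak}
A \emph{weak solution} of \eqref{pb} is a bounded function $f$ on $(0,T_*)\times\Omega\times\R^n$, with $f\in L^2(I\times\Omega;H^s_{\rm loc}(V))$ for all $I\subset\subset(0,T_*)$, such that
\[\int(fY\varphi+g\varphi)\,dt\,dx\,dv+\int\langle\cL f,\varphi\rangle\,dt\,dx=0\]
for all $\varphi\in C^1_c((0,T_*)\times\overline\Omega\times V)$ with $\varphi=\varphi\circ\cR$ on $\Sigma$.
\end{defi}

\begin{defi}
Let $U\subset\R^n$ be open, and let $S$ be a compact subset of $[t_1,t_2]\times(U\cap\overline\Omega)\times V$.
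A locally Lipschitz function $\phi$ on $[t_1,t_2]\times(U\cap\overline\Omega)\times\R^n$ is a \emph{barrier for $f$ with core $S$} if $|\phi|\leq C(1+|v|)^s$, $D^2_v\phi$ is continuous near $S$, and $f\leq\phi$ outside $S$.
We then write
\[w=(f-\phi)_+,\qquad H=g+\cL\phi-Y\phi,\]
and extend $w$ by zero to $x\notin U$.
\end{defi}

\begin{lem}\label{lem-energy}
Any weak solution $f$ has a bounded trace on $\Sigma$, and this trace satisfies $f=f\circ\cR$.
Let $\phi$ be a barrier, and let $\varphi$ be a Lipschitz function such that $w\varphi=0$ for $t$ near $t_1$ and $t_2$.
Then
\begin{equation}\label{energy}
-\frac12\int w^2Y\varphi+\int\cE(w,w\varphi)\,dt\,dx+\cG(\varphi)=\int Hw\varphi+\frac12\int_\Sigma w^2\varphi\,v\cdot\nu,
\end{equation}
where $\cG$ is a linear functional.
If $\varphi\geq0$, then
\begin{equation}\label{good}
\cG(\varphi)\geq\int(w\varphi)(t,x,v)\int(\phi-f)_+(t,x,v+h)K\,dh\,dt\,dx\,dv\geq0.
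\end{equation}
If in addition $\varphi(t,x,\cdot)$ has compact support in $V$, then
\begin{equation}\label{convex}
2\cE(w,w\varphi)\geq\cE(w^2,\varphi).
\end{equation}
\end{lem}

\begin{proof}
The construction of the trace is standard \cite{Mis,OS}, and we recall it.
By (K1) and (K3), $Yf\in L^2_{t,x}H^{-s}_{\rm loc}(V)$, locally in time.
Near a point of $\partial\Omega$, translate $f$ inwards by $C\eps$ and mollify it in $(t,x)$ at scale $\eps$.
Both operations commute with $Y$.
The resulting functions $f_\eps$ are uniformly bounded, and $f_\eps\to f$ in $L^2H^s_{\rm loc}$, $Yf_\eps\to Yf$ in $L^2H^{-s}_{\rm loc}$, up to the boundary.
Green's formula for $(f_\eps-f_{\eps'})^2\,v\cdot\nabla d$, times a cutoff, shows that $f_\eps$ converges in $L^2_{\rm loc}(\Sigma,(v\cdot\nu)^2)$.
The limit is the trace, and it inherits local bounds from $f$.
Green's formula for $f_\eps\varphi$ and Definition~\ref{def-weak} give $\int_\Sigma f\varphi\,v\cdot\nu=0$ whenever $\varphi=\varphi\circ\cR$.
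Hence $f=f\circ\cR$.

Next, apply Green's formula to $(f_\eps-\phi)_+^2\varphi$, using a partition of unity near $S$.
Since $(f_\eps-\phi)_+\varphi\rightharpoonup w\varphi$ in $L^2H^s_{\rm loc}$, we obtain
\[-\frac12\int w^2Y\varphi=\int\langle\cL f,w\varphi\rangle+\int(g-Y\phi)w\varphi+\frac12\int_\Sigma w^2\varphi\,v\cdot\nu.\]
Writing $f=\phi+w-(\phi-f)_+$ gives \eqref{energy}, with $\cG(\varphi)=\int\langle\cL(\phi-f)_+,w\varphi\rangle$.

For \eqref{good} it suffices to show that $-\cE(a,b)\geq\iint a(v+h)b(v)K$ when $a,b\in H^s$ are nonnegative, compactly supported in $V$, and $ab=0$.
Take $u_i\in C^\infty_c(V)$ converging to $b-a$ in $H^s$ and a.e.
Take smooth $1$-Lipschitz functions $G_i\geq0$, vanishing on $(-\infty,0]$ and converging uniformly to the positive part.
For the pair $G_i(-u_i)$, $G_i(u_i)$ the claim holds with equality.
This pair converges to $a,b$ in $H^s$, by dominated convergence in the Gagliardo seminorm, and Fatou's lemma gives the claim.
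Finally, \eqref{convex} follows by approximation from the inequality $\cL(w^2)\geq2w\cL w$ for smooth functions.
\end{proof}

\begin{lem}[Comparison]\label{lem-comp}
Let $\phi$ be a barrier for $f$ with core $S$.
Assume that $H\leq0$ in $S$, that $f\leq\phi$ for $t$ near $t_1$, and that
\[\textrm{either}\quad\phi\geq\phi\circ\cR\ \textrm{ on }\Sigma_-,\qquad\textrm{or}\quad f\leq\phi\ \textrm{ on }\Sigma_-\cap S.\]
Then $f\leq\phi$ for $t_1<t<t_2$.
\end{lem}

\begin{proof}
In both cases $w\leq w\circ\cR$ on $\Sigma_-$.
Thus the boundary term in \eqref{energy} is nonpositive when $\varphi=\varphi(t)\geq0$.
By (K3) and \eqref{good} we get $\frac{d}{dt}\int w^2\leq2\Lambda\int w^2$, and so $w\equiv0$.
\end{proof}

\section{Barriers: tubes around trajectories}\label{sec-barriers}

From now on
\[m=\frac1{2s}>\frac12.\]
We translate time so that the point under study is at $t=0$.
We fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

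\subsection{Coordinates}

An \emph{interior chart} is a ball $U\subset\Omega$ with the map $\psi(x)=x$.
A \emph{boundary chart} is a ball $U$ of small structural radius, centered at a point $\bar x\in\partial\Omega$, with the map $\psi=(\psi',d)$.
Here $\psi'(x)\in\R^{n-1}$ is obtained by taking the point of $\partial\Omega$ closest to $x$ and projecting it onto the tangent plane at $\bar x$.
This map is a diffeomorphism with structural bounds, and $D\psi\,\nabla d=e_n$.
Thus $\cR_x$ changes the sign of the last component of $D\psi(x)v$, which is $v\cdot\nu$, and preserves the others.

Given a chart and a smooth \emph{reference curve} $y(t)$, we use the coordinates
\[q=\psi(x)-y(t),\qquad p=D\psi(x)v-\dot y(t).\]
Define $F$ by $F(\psi(x),D\psi(x)v)=D^2\psi(x)[v,v]$.
Then
\begin{equation}\label{char}
Yq=p,\qquad Yp=F(y+q,\dot y+p)-\ddot y.
\end{equation}
In a boundary chart $p_n=v\cdot\nabla d-\dot y_n$, and therefore
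\begin{equation}\label{compat}
|p|\geq|p\circ\cR|\quad\textrm{on }\Sigma_-\quad\textrm{if }\dot y_n\leq0,\qquad\textrm{with equality if }\dot y_n=0.
\end{equation}

Two structural constants $c_1\leq1\leq C_1$ will be determined by the geometry in Section~\ref{sec-domains}.
Times will satisfy $|t|\leq T_0$, where $T_0$ is smaller than a structural constant.
We always assume that every $(q,p)$ with $|q|\leq T_0$ and $|p|\leq c_1$ corresponds to a point of $U\times V$.
Hypotheses on $Yp$ refer to this range.

\subsection{The regularized distance}

Let $\Gamma$ be a large constant, to be fixed in \eqref{Gamma}.

\begin{defi}\label{def-tube}
A \emph{tube} over $[-T_0,-\tau]$, with $\tau>0$, consists of a chart, a reference curve $y$, an exponent $\beta$, and a smooth function $k(t)\geq0$, such that on this interval
\begin{equation}\label{tube}
Yp=-k(t)e_n+E,\qquad|E|\leq C_1\bigl(|q|+|p|+|t|^{m-1}\bigr),
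\end{equation}
and one of the following holds.
\begin{itemize}
\item \emph{Free tube}: $k\equiv0$ and $\beta=\frac12$. Either the chart is interior, or $\dot y_n\leq0$ and $y_n\geq\Gamma^2|t|^{m+1}$.
\item \emph{Flat tube}: the chart is a boundary chart, $y_n\equiv0$, $k\equiv0$, and $\beta=\frac12$.
\item \emph{Gliding tube}: the chart is a boundary chart, $y_n\equiv0$, $\frac12\leq\beta\leq\frac m2$, and
\[k\geq\Gamma|t|^{m-1},\qquad|t\dot k|\leq\bigl(2\beta-\tfrac12\bigr)k.\]
\end{itemize}
\end{defi}

In all cases $\beta\leq\beta_0:=\frac12\max\{1,m\}<m$.
We measure the distance to the reference curve by
\[\rho^2=|p|^2+2k(t)q_n+\frac{|q|^2}{t^2}.\]
Note that $kq_n\geq0$ for $x\in\overline\Omega$.
For $\tau<T\leq T_0$ we set
\[r_T(t)=\Gamma T^m|t/T|^\beta,\qquad\xi_T=\frac\rho{r_T(t)},\qquad\cC_T=\{-T<t<-\tau,\ \xi_T<1\}.\]
The sets $\cC_T$ increase with $T$, because $\beta<m$.
To control the tails we use
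\[\Psi(\xi)=\frac8s\,\xi^s\min\{1,(8\xi-7)_+\}.\]

\begin{prop}\label{prop-barrier}
Let $\Gamma>\max\{32C_1,32^m\}$, $16C_1T_0\leq1$, and $\Gamma T_0^m\leq c_1$.
In any tube, for $-T\leq t\leq-\tau$, the function $\xi=\xi_T$ has the following properties.
\begin{itemize}
\item[(a)] $\xi\geq\xi\circ\cR$ on $\Sigma_-$, with equality in flat and gliding tubes.
In a free tube, all $(t,q,p)$ with $t\leq-T/32$ and $\xi\leq1$ correspond to points with $x\in\Omega$.
\item[(b)] $Y\xi\geq0$ in $\{\frac14\leq\xi\leq1\}$.
\item[(c)] $|\cL\zeta(16\xi^2)|+|\cL\Psi(\xi)|\leq C_2\,r_T(t)^{-2s}$ in $\{\xi\leq\frac34\}$, where $C_2$ is structural and does not depend on $\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The first assertion follows from \eqref{compat}.
For the second, note that $d=y_n+q_n$ in a boundary chart, and that $|q|\leq\Gamma T^m|t|<\Gamma^2|t|^{m+1}$.

(b) The two terms containing $kp_n$ cancel in $Y\rho^2$, and we find
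\[Y\rho^2=2p\cdot E+2\dot kq_n+\frac{2q\cdot p}{t^2}+\frac{2|q|^2}{|t|^3}.\]
Set $X=|q|/|t|$.
Since $2\beta\geq1$,
\begin{align*}
|t|Y\rho^2+2\beta\rho^2&\geq|p|^2-2X|p|+3X^2+kq_n-2|t||p||E|\\
&\geq\tfrac12\rho^2-4C_1|t|\rho^2-2C_1\rho|t|^m.
\end{align*}
If $\xi\geq\frac14$, then $\rho\geq\Gamma|t|^m/4\geq8C_1|t|^m$, so the right hand side is nonnegative.
This means that $Y(\rho^2|t|^{-2\beta})\geq0$.

(c) As a function of $v$, $\xi^2$ is $|p|^2/r_T^2$ plus a nonnegative constant.
The bound for $\zeta(16\xi^2)$ then follows from \eqref{L-smooth}.
Moreover, if $\xi\leq\frac34$ at $v$, then $\xi\leq\frac34+C|h|/r_T$ at $v+h$.
Since $\Psi$ vanishes on $[0,\frac78]$, (K1) gives
\[0\leq\cL\Psi(\xi)\leq C\int_{|h|\geq cr_T}(|h|/r_T)^sK\,dh\leq Cr_T^{-2s}.\qedhere\]
\end{proof}

We now fix a structural constant $\Gamma>\max\{32C_1,32^m\}$ such that
\begin{equation}\label{Gamma}
C_2\int_{-T}^0r_T(t)^{-2s}dt\leq\frac{C_2\Gamma^{-2s}}{1-2s\beta_0}\leq\frac14.
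\end{equation}

\subsection{The initial layer}

A tube stops at $t=-\tau$.
A cruder barrier bridges the remaining time.

\begin{lem}\label{lem-layer}
Let $f$ be a weak solution with $|f|,|g|\leq1$.
Let $2\tau\leq T_0$ and $0<r_0\leq c_1/300$.
Assume that on $[-2\tau,\tau]$ a reference curve satisfies
\[|Yp|\leq C_1(|q|+|p|)+r_0/\tau,\]
and that either the chart is interior or $\dot y_n\leq0$.
Define
\begin{align*}
A_0&=\{|t|<\tau,\ |p|+|q|/\tau<r_0\},\\
A_1&=\{-2\tau<t<-\tau,\ |p|+|q|/\tau<300r_0\}.
\end{align*}
Then,
\[\osc_{A_0}f\leq\osc_{A_1}f+C\tau r_0^{-2s}.\]
\end{lem}

\begin{proof}
Let $D=|p|^2+|q|^2/\tau^2+r_0^2$.
Then $|YD|\leq(4C_1+2/\tau)D\leq3D/\tau$, so the function
\[\Theta=e^{3(t/\tau-1)}D/(2r_0^2)\]
satisfies $Y\Theta\geq0$.
We have $\Theta\leq1$ in $A_0$, and $|p|+|q|/\tau<300r_0$ wherever $\Theta\leq2$.
Thus
\[\phi=\sup_{A_1}f+2\zeta(\Theta)+Cr_0^{-2s}(t+2\tau)\]
is a barrier with core $\{\Theta\leq2\}$, and $f\leq\phi$ for $t<-\tau$.
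By \eqref{L-smooth} we have $H\leq0$ if $C$ is large, and by \eqref{compat} we have $\phi\geq\phi\circ\cR$ on $\Sigma_-$.
Lemma~\ref{lem-comp} gives $f\leq\phi$ up to time $\tau$, or up to the final time if that comes first.
The same argument applies to $-f$.
\end{proof}

\section{Compactness: arbitrarily many reflections}\label{sec-compact}

After rescaling a gliding tube, the principal part of $Y$ will be
\begin{equation}\label{Z}
Z=\partial_t+p'\cdot\nabla_{q'}+\mu\bigl(p_n\partial_{q_n}-k(t)\partial_{p_n}\bigr)\qquad\textrm{in }\{q_n>0\},
\end{equation}
where $\mu\geq1$ measures the number of reflections per unit time.
We call a Lipschitz function $\varphi$ \emph{admissible} if it is even in $p_n$ on $\{q_n=0\}$.
We write
\[\|\varphi\|_*=\|\varphi\|_{L^\infty}+\|\nabla_p\varphi\|_{L^\infty}.\]
For $\sigma\in(0,1)$ and a group of variables $X$, let
\[\|u\|_{\sigma;X}=\|u\|_{L^1}+\sup_e|e|^{-\sigma}\|u(\cdot+e)-u\|_{L^1}.\]
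Here $e$ ranges over the translations in the variables $X$, and the $L^1$ norms are taken in all variables.
We omit $X$ when it consists of all variables.

\begin{prop}\label{prop-compact}
Let $C_0\geq1$.
Assume that either $k\equiv0$ and $\mu=1$, or $C_0^{-1}\leq k\leq C_0$, $|\dot k|\leq C_0$, and $\mu\geq1$.
Let $u$ be a function on $\{q_n>0\}$, supported in $\{|(t,q,p)|\leq C_0\}$, such that
\[\|u\|_{s;p}\leq N,\qquad\Bigl|\int uZ\varphi\Bigr|\leq N\|\varphi\|_*\quad\textrm{for all admissible }\varphi.\]
Let $\bar u$ be the extension of $u$ that is invariant under $(q_n,p_n)\mapsto(-q_n,-p_n)$.
Then,
\[\|\bar u\|_\sigma\leq CN.\]
The constants $\sigma>0$ and $C$ depend only on $n$, $s$, and $C_0$, and not on $\mu$.
\end{prop}

We will apply the next lemma twice, in two different systems of coordinates.

\begin{lem}\label{lem-hypo}
Let $u(t,q,p)$ be defined on $\R\times M\times\R^n$, where $M$ is $\R^n$ or the product of $\R^{n-1}$ with a circle.
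Let $Y_0=\partial_t+p\cdot\nabla_q$.
Assume that $u$ is supported in $\{|p|\leq P\}$ with $P\geq1$, that $\|u\|_{\sigma;p}\leq N$, and that $|\int uY_0\varphi|\leq N\|\varphi\|_*$ for all $\varphi\in C_c^\infty$.
Then $\|u\|_{\sigma/3}\leq CPN$, with $C$ depending only on $n$ and $\sigma$.
\end{lem}

\begin{proof}
Mollification in $q$ preserves the hypotheses, so we may assume $\nabla_qu\in L^1$.
Let $D(\ell)=\sup_{|e|\leq\ell}\|u(t,q+e,p)-u\|_{L^1}$.
For $\eps\in(0,1]$, let $u_\eps=u*\varrho_\eps$, where $\varrho_\eps(q,p)$ is a mollifier at scale $\eps^3$ in $q$ and $\eps$ in $p$.
Then
\[\|u-u_\eps\|_{L^1}\leq N\eps^\sigma+D(\eps^3),\qquad Y_0u_\eps=(Y_0u)*\varrho_\eps+u*(p\cdot\nabla_q\varrho_\eps).\]
The kernel $p\cdot\nabla_q\varrho_\eps$ has zero mean in $q$.
Hence $Y_0u_\eps$ is a measure of total variation at most $CN\eps^{-1}+C\eps^{-2}D(\eps^3)$.
Integrating along the flow of $Y_0$, we get
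\begin{equation}\label{flow}
\|u(t\pm\eps^2,q\pm\eps^2p,p)-u\|_{L^1}\leq C\bigl(N\eps^\sigma+D(\eps^3)\bigr).
\end{equation}

Now translate $p$ by $e$, flow for a time $\eps^2$, translate $p$ by $-e$, and flow for a time $-\eps^2$.
These four maps preserve the measure, and their composition is the translation of $q$ by $\eps^2e$.
Taking $|e|\leq A\eps$, with $A\geq1$, we find
\[D(A\eps^3)\leq C_*D(\eps^3)+CAN\eps^\sigma,\]
where $C_*$ does not depend on $A$.
Choose $A^{\sigma/3}=2C_*$.
Since $D\leq2N$ and $\sup_\ell\ell^{-\sigma/3}D(\ell)$ is finite, it follows that $D(\ell)\leq CN\ell^{\sigma/3}$.

Finally, mollifying in $q$ at scale $P\eps^2$ shows that
\[\|u(t,q\pm\eps^2p,p)-u\|_{L^1}\leq CD(P\eps^2).\]
Together with \eqref{flow}, this controls the translations in $t$.
\end{proof}

We will also use that $\|u\|_{\sigma;X}$ is comparable to
\[\|u\|_{L^1}+\sup_{0<\ell<1}\ell^{-\sigma-\dim X}\iint_{|X-\bar X|<\ell}|u(X)-u(\bar X)|,\]
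where the remaining variables are integrated as well.
Consequently, the following two operations increase $\|u\|_{\sigma;X}$ at most by a factor $CA^C$: multiplication by a function with Lipschitz norm at most $A$ in $X$, and an $A$-bi-Lipschitz change of the variables $X$.
Both may depend on the remaining variables, and it is enough that the bounds hold locally in a $1/A$-neighborhood of the support.

\begin{proof}[Proof of Proposition \ref{prop-compact}]
Let $\bar Z$ be the operator \eqref{Z} with $k$ replaced by $k\sgn q_n$.
For any Lipschitz function $\varphi$ on $\R^{1+2n}$, the sum of $\varphi$ and its mirror image is admissible.
Hence
\begin{equation}\label{Zbar}
\Bigl|\int\bar u\,\bar Z\varphi\Bigr|\leq2N\|\varphi\|_*.
\end{equation}
If $k\equiv0$ and $\mu=1$, Lemma~\ref{lem-hypo} gives the result.
So we assume $k>0$.

\vspace{2mm}

{\em Step 1.} We first gain regularity in $q_n$.
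By \eqref{Zbar},
\[\Bigl|\int\bar u\,(\partial_t+p'\cdot\nabla_{q'}+\mu p_n\partial_{q_n})\varphi\Bigr|\leq C\mu N\|\varphi\|_*.\]
In the variables $(\mu t,\mu q',q_n,p)$ the operator on the left is $\mu Y_0$, and the constant Jacobian multiplies all integrals by the same factor.
Thus Lemma~\ref{lem-hypo} gives
\begin{equation}\label{step1}
\|\bar u\|_{\sigma_1;(q_n,p)}\leq CN,\qquad\sigma_1=s/3.
\end{equation}

\vspace{2mm}

{\em Step 2.} We pass to action-angle variables.
Let
\[a=\bigl(p_n^2+2k(t)|q_n|\bigr)^{1/2},\qquad\omega=\frac{k(t)}a,\qquad
\vartheta=\begin{cases}-p_n/a&\textrm{if }q_n\geq0\\2+p_n/a&\textrm{if }q_n\leq0,\end{cases}\]
with $\vartheta\in\R/4\mathbb Z$.
The map $(q_n,p_n)\mapsto(\vartheta,\omega)$ is a homeomorphism from $\R^2\setminus\{0\}$ onto $(\R/4\mathbb Z)\times(0,\infty)$, and $dq_n\,dp_n=k^2\omega^{-4}d\vartheta\,d\omega$.
For $\eps\in(0,1)$, on $\{\eps/2\leq a\leq C\}$, this map and its inverse are locally Lipschitz, jointly with $t$, with constant $C\eps^{-C}$.
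They do not involve $\mu$.
Since $\bar Z(a^2)=2\dot k|q_n|$, we have
\begin{equation}\label{action}
|\bar Za|\leq Ca,\qquad|\bar Z\omega|\leq C\omega,\qquad|\bar Z\vartheta-\mu\omega|\leq C.
\end{equation}

Let $u_1=\zeta(a/\eps)\bar u$.
Comparing $\bar u$ with its mollification in $p_n$ at scale $\sqrt\eps$, we find
\begin{equation}\label{small-a}
\|\bar u-u_1\|_{L^1}\leq\int_{|p_n|\leq2\eps}|\bar u|\leq CN\eps^{s/2}.
\end{equation}
Let $u_2=k^2\omega^{-4}u_1$, regarded as a function of $(t,q',\vartheta,p',\omega)$.
We write $N_\eps$ for any quantity of the form $C\eps^{-C}N$.
By \eqref{step1},
\begin{equation}\label{u2}
\|u_2\|_{\sigma_1;(\vartheta,p',\omega)}\leq N_\eps.
\end{equation}
Apply \eqref{Zbar} to $\zeta(a/\eps)\varphi$, where $\varphi$ is a smooth function of the new variables.
By \eqref{action},
\begin{equation}\label{u2-eq}
\begin{split}
\Bigl|\int u_2\,(\partial_t+p'\cdot\nabla_{q'}&+\mu\omega\,\partial_\vartheta)\varphi\Bigr|\\
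&\leq N_\eps\bigl(\|\varphi\|_{L^\infty}+\|\nabla_{p',\omega}\varphi\|_{L^\infty}+\|\partial_\vartheta\varphi\|_{L^\infty}\bigr).
\end{split}
\end{equation}

\vspace{2mm}

{\em Step 3.} The operator in \eqref{u2-eq} is free transport, with position $(q',\vartheta/\mu)$ and velocity $(p',\omega)$.
Let $u_3$ be the mollification of $u_2$ in $\vartheta$ at a scale $\ell\in(0,1)$.
Then $u_3$ satisfies \eqref{u2-eq} without the term $\partial_\vartheta\varphi$, and with $N_\eps/\ell$ in place of $N_\eps$.
We apply Lemma~\ref{lem-hypo} to $u_3$, with $P=C/\eps$; recall that its constant does not depend on the length of the circle.
Since $\|u_2-u_3\|_{L^1}\leq N_\eps\ell^{\sigma_1}$, every translation $e$ in $(t,q')$ satisfies
\[\|u_2(\cdot+e)-u_2\|_{L^1}\leq N_\eps\bigl(\ell^{\sigma_1}+\ell^{-1}|e|^{\sigma_1/3}\bigr).\]
For $|e|<1$ we take $\ell=|e|^{\sigma_1/6}$.
Recalling \eqref{u2}, we get $\|u_2\|_{\sigma_2}\leq N_\eps$ with $\sigma_2=\sigma_1^2/6$.

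Undoing the change of variables gives $\|u_1\|_{\sigma_2}\leq N_\eps$.
By \eqref{small-a}, for all $e\in\R^{1+2n}$,
\[\|\bar u(\cdot+e)-\bar u\|_{L^1}\leq CN\bigl(\eps^{s/2}+\eps^{-C}|e|^{\sigma_2}\bigr).\]
We conclude by taking $\eps$ to be a small power of $|e|$.
\end{proof}

\section{Regularity in tubes}\label{sec-tubes}

In this section we show that the oscillation of a solution decays along any tube.

\begin{prop}\label{prop-osc}
Let $f$ be a weak solution with $|f|,|g|\leq1$, and consider any tube over $[-T_0,-\tau]$.
Then,
\[\osc_{\cC_T}f\leq C(T/T_0)^{\alpha_1}\qquad\textrm{for}\quad32\tau\leq T\leq T_0.\]
The constants $C$ and $\alpha_1>0$ are structural.
\end{prop}

This will follow by iterating the next lemma.
Measures of sets are taken in the coordinates $(t,q,p)$.

\begin{lem}\label{lem-growth}
There are structural constants $c_0,\theta,\alpha_0\in(0,1)$ with the following property.
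Consider a tube, let $32\tau\leq T\leq T_0$ and $\xi=\xi_T$, and set
\[\cP=\{-\tfrac78T<t<-\tfrac34T,\ \xi<c_0\}.\]
Let $u$ be a weak solution with right hand side $|g|\leq\alpha_0/T$, such that
\[u\leq1+\alpha_0\Psi(\xi)\quad\textrm{in }(-T,-\tau)\times(U\cap\Omega)\times\R^n\]
and $|\{u\leq0\}\cap\cP|\geq\frac12|\cP|$.
Then,
\[u\leq1-\theta\quad\textrm{in}\quad\{-T/8<t<-\tau,\ \xi\leq\tfrac14\}.\]
\end{lem}

\begin{proof}
{\em Step 1 (rescaling).}
Let $r=\Gamma T^m$.
Let $\mu=Tk(-T)/r\geq1$ in a gliding tube, and $\mu=1$ otherwise.
In Steps 1--4 we use the variables
\[t/T,\qquad q'/(rT),\qquad\mu q_n/(rT),\qquad p/r,\]
which we still call $(t,q,p)$, and we take $t\in[-1,-\frac1{32}]$.
In a gliding tube we divide $k$ by its value at the initial time.
It then satisfies the hypotheses of Proposition~\ref{prop-compact} with a structural $C_0$, once it is extended by constants.

In these variables $TY=Z+E\cdot\nabla_p$, where $Z$ is given by \eqref{Z} and the rescaled field $E$ is bounded in $\{\xi\leq1\}$ by \eqref{tube}.
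Moreover,
\begin{equation}\label{xi}
\xi^2=|t|^{-2\beta}\Bigl(|p|^2+2k(t)q_n+\frac{|q'|^2+q_n^2/\mu^2}{t^2}\Bigr).
\end{equation}
The set $\{\xi\leq1\}$ is bounded, and $|TY\xi^2|\leq C$ on it, uniformly in $\mu$.
In a free tube this set does not meet the boundary, and we call every Lipschitz function admissible.
In the other tubes the domain is $\{q_n>0\}$.

For fixed $(t,x)$, the map $p\mapsto v$ is affine, and its linear part is $r$ times a matrix of bounded distortion.
Also $Tr^{-2s}=\Gamma^{-2s}$.
Thus $T\cL$ satisfies (K1)--(K3) in the variable $p\in B_1$, with structural constants.
We still write $K$, $\Xi$, and $\cE$ for the rescaled objects.

\vspace{2mm}

{\em Step 2 (energy estimates).}
Let $\eps\in[\alpha_0,1]$.
Let $\Phi=\Phi_0(t,\xi^2)$, with $\Phi_0$ smooth and $0\leq\Phi_0\leq1$, be supported in $\{-1<t<-\frac1{32},\ \xi<\frac34\}$.
Then $\Psi(\xi)-\Phi$ is a barrier for the solution $(u-1)/\eps$, and
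\begin{equation}\label{def-w}
w=\Bigl(\frac{u-1}\eps-\Psi(\xi)+\Phi\Bigr)_+
\end{equation}
satisfies $0\leq w\leq\Phi$.

We have $dt\,dx\,dv={\rm const}\cdot\mathcal J\,dt\,dq\,dp$, where $\mathcal J=|\det D\psi(x)|^{-2}$.
Apply \eqref{energy} to $\varphi/\mathcal J$, with $\varphi$ admissible.
The boundary term vanishes by Proposition~\ref{prop-barrier}(a), and we get
\begin{equation}\label{energy2}
-\frac12\int w^2\bigl(Z\varphi+E\cdot\nabla_p\varphi+c\,\varphi\bigr)+\int\cE(w,w\varphi)+\cG(\varphi)=\int Hw\varphi.
\end{equation}
Here $c=-TY\mathcal J/\mathcal J$ is bounded, and the rescaled $\cG$ satisfies \eqref{good}.
By \eqref{L-smooth} and Proposition~\ref{prop-barrier}(c), the rescaled $H$ satisfies $|H|\leq C(1+\|\Phi_0\|_{C^2})$ on the support of $\Phi$.

Let $N=(1+\|\Phi_0\|_{C^2})\,|\{w>0\}|$.
Taking $\varphi=1$, we find
\begin{equation}\label{cacc}
\int\|w\|_{H^s_p}^2\,dt\,dq+\cG(1)\leq CN.
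\end{equation}
By the Cauchy--Schwarz inequality, $\|w^2\|_{s;p}\leq CN$.
Moreover,
\[|\cE(w,w\varphi)|\leq C\|w\|_{H^s_p}^2\|\varphi\|_*,\qquad|\cG(\varphi)|\leq\cG(1)\|\varphi\|_{L^\infty},\]
so that \eqref{energy2} gives $|\int w^2Z\varphi|\leq CN\|\varphi\|_*$.
By Proposition~\ref{prop-compact}, or by Lemma~\ref{lem-hypo} in a free tube,
\begin{equation}\label{besov}
\|w^2\|_\sigma\leq CN,\qquad\textrm{and hence}\qquad\|w^2\|_{L^{1+\eps_0}}\leq CN.
\end{equation}
Here $w$ is extended by symmetry if necessary, $\sigma$ and $\eps_0>0$ are structural, and the second bound is the Sobolev embedding.
Finally, \eqref{energy2}, \eqref{convex}, and \eqref{cacc} give
\begin{equation}\label{subsol}
-\int w^2Z\varphi\leq C(\Phi_0)\|\varphi\|_{L^2_{t,q}H^1_p}
\end{equation}
for all admissible $\varphi\geq0$ supported in $\{\xi<\frac34\}$.

\vspace{2mm}

{\em Step 3 (De Giorgi iteration).}
For $0\leq i\leq\infty$, let $\ell_i=\frac12+2^{-i-1}$ and
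\[\cF_i=\bigl\{|t+\tfrac18|<\tfrac1{32}(1+2^{-i}),\ \xi<\tfrac38+2^{-i-3}\bigr\},\qquad a_i=|\{u>1-\eps\ell_i\}\cap\cF_i|.\]
Take $\Phi$ supported in $\cF_i$, with $\Phi\leq\ell_i$, $\Phi=\ell_i$ in $\cF_{i+1}$, and $\|\Phi_0\|_{C^2}\leq C4^i$.
Then $|\{w>0\}|\leq a_i$, and $w\geq2^{-i-2}$ on the set defining $a_{i+1}$.
By \eqref{besov},
\[a_{i+1}\leq(C16^ia_i)^{1+\eps_0}.\]
Thus there is a structural $\delta_0>0$ such that
\begin{equation}\label{DG}
|\{u>1-\eps\}\cap\cF_0|\leq\delta_0\quad\Longrightarrow\quad u\leq1-\eps/2\ \textrm{ in }\cF_\infty.
\end{equation}

\vspace{2mm}

{\em Step 4 (blow-up).}
We claim that, if $c_0$ is small, there is a structural $\theta>0$ such that
\begin{equation}\label{claim}
u\leq1-2\theta\quad\textrm{in }\cF_\infty\qquad\textrm{whenever }\alpha_0\leq2\theta.
\end{equation}
If not, there are tubes, scales, kernels, and solutions $u_j$ which satisfy the hypotheses with $\alpha_0=1/j$, and for which $\sup_{\cF_\infty}u_j>1-1/j$.
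Along a subsequence the tubes are of the same type, $\beta_j\to\beta$, $\mu_j\to\mu\in[1,\infty]$, and $k_j\to k$ uniformly.
Then $\xi_j$ converges locally uniformly to the function $\xi$ in \eqref{xi}, with $1/\infty=0$.
Let
\[\cO=\{-\tfrac{15}{16}<t<-\tfrac1{20},\ \xi<\tfrac23\},\]
with $q_n\geq0$ unless the tubes are free.
We fix $\Phi_0$ such that $\Phi_0(t,\xi^2)=1$ in $\cO$, and we denote by $w_{j,\eps}$ the functions \eqref{def-w}.

On compact subsets of $\cO$ we have $w_{j,1}=(u_j)_+$ for large $j$.
By \eqref{besov}, along a subsequence $(u_j)_+\to u_\infty$ a.e.\ in $\cO$, with $0\leq u_\infty\leq1$.
Letting first $j\to\infty$ and then $\eps\to0$, we have
\[w_{j,\eps}\longrightarrow\bigl(1-(1-u_\infty)/\eps\bigr)_+\searrow\chi:=\mathbf 1_{\{u_\infty=1\}}\qquad\textrm{a.e.\ in }\cO.\]
By \eqref{DG} and the hypothesis on $\cP$,
\begin{equation}\label{two-phases}
|\{\chi=1\}\cap\cF_0|\geq\delta_0,\qquad|\{\chi=0\}\cap\cP|\geq\tfrac12|\cP|>0.
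\end{equation}
We now show that $\chi$ is too rigid for this to be possible.

\vspace{1mm}

{\em (a) The function $\chi$ does not depend on $p$.}
We may take the sets $\Xi_j(z)$ in (K2) to depend measurably on $z=(t,q,p)$, by using all the directions along which the lower bound holds a.e.
Let $\pi(z,e)$ be a weak-$*$ limit of $\mathbf 1_{\Xi_j(z)}(e)$.
It is even in $e$, takes values in $[0,1]$, and satisfies $\int_{S^{n-1}}\pi(z,e)\,de\geq c_*>0$ for a.e.\ $z$.
By \eqref{good}, \eqref{cacc}, and (K2), letting $j\to\infty$,
\[\iint\chi(z)\bigl(1-\eps-u_\infty(t,q,p+h)\bigr)_+\,\pi(z,h/|h|)\,dh\,dz\leq C\eps.\]
The integral is over the pairs such that $z$ and $(t,q,p+h)$ lie in $\cO$.

Let $\eps\to0$.
For a.e.\ $(t,q)$, the section of $\cO$ is a ball $B$, and the set $A=\{p\in B:\chi=1\}$ has the following property.
For every $p$ in a subset $A'\subset A$ of full measure, there is a symmetric cone with vertex $p$, whose directions have measure at least $c_*$, and whose intersection with $B$ lies in $A$ up to a null set.

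Let $\bar A$ be the closure of $A'$ in $B$.
The set $A$ has positive lower density at every point of $\bar A$, so $|\bar A\setminus A|=0$.
Suppose that $\emptyset\neq\bar A\neq B$.
Then there is an open ball $B'\subset\subset B$, disjoint from $\bar A$, with a point $p_*\in\bar A\cap\partial B'$.
If $p\in A'$ is close to $p_*$, the directions of the lines through $p$ that miss $B'$ have measure less than $c_*$.
Hence $|A\cap B'|>0$, which is impossible.
Thus $A$ is null or has full measure in $B$, and $\chi=\chi(t,q)$.

\vspace{1mm}

{\em (b) The function $\chi$ is monotone along segments.}
We use the following fact.
Let $\mathbf e$ be a constant vector, and suppose that a characteristic function $\chi$ satisfies
\begin{equation}\label{one-sided}
-\int\chi\,\partial_{\mathbf e}\varphi_1\leq C\|\varphi_1\|_{L^2}
\end{equation}
for all smooth $\varphi_1\geq0$ supported in an open set.
Then $\partial_{\mathbf e}\chi\leq0$ there.
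Indeed, the positive parts of the mollifications of $\partial_{\mathbf e}\chi$ are bounded in $L^2_{\rm loc}$, so $\partial_{\mathbf e}\chi\leq G$ for some $G\in L^2_{\rm loc}$.
On a.e.\ line parallel to $\mathbf e$, the function $\chi$ is then the sum of a continuous function and a nonincreasing one, and it cannot jump from $0$ to $1$.

Assume first that $\mu<\infty$.
In \eqref{subsol} take $\varphi=\varphi_1(t,q)\varphi_2(p)$ supported in the interior of $\cO$, where $\varphi_2$ is a probability density concentrated near its barycenter $\bar p$.
In the limit the term containing $\partial_{p_n}\varphi$ vanishes, by (a).
We obtain \eqref{one-sided} with $\mathbf e=(1,\bar p',\mu\bar p_n)$, near any $(t,q)$ such that $(t,q,\bar p)$ is interior to $\cO$.

Assume now that $\mu=\infty$.
Use the same test functions, and divide \eqref{subsol} by $\mu_j$.
We get $\bar p_n\partial_{q_n}\chi\leq0$ for small $\bar p_n$ of either sign, and so $\chi=\chi(t,q')$.
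Next, take the admissible functions
\[\varphi=k_j(t)\,\varphi_1(t,q')\,\varphi_2(p')\,\varphi_3\bigl(p_n^2+2k_j(t)q_n\bigr),\]
where $\varphi_3\geq0$ is a bump concentrated near $0$.
They are annihilated by $p_n\partial_{q_n}-k_j\partial_{p_n}$.
Thus, uniformly in $j$,
\[Z_j\varphi=k_j\varphi_2\varphi_3\,(\partial_t+p'\cdot\nabla_{q'})\varphi_1+O(\varphi_1).\]
The integral of $k_j\varphi_3$ in $(q_n,p_n)$ is a positive constant.
So we obtain \eqref{one-sided} in the variables $(t,q')$, with $\mathbf e=(1,\bar p')$, near any $(t,q')$ such that $(t,(q',0),(\bar p',0))\in\cO$.

\vspace{1mm}

{\em (c) Contradiction.}
By \eqref{two-phases}, $\chi$ has Lebesgue points $(t_1,q^1)$ and $(t_2,q^2)$, with values $1$ and $0$ respectively, such that $(t_1,q^1,0)\in\cF_0$ and $(t_2,q^2,0)\in\cP$.
If $\mu<\infty$ we choose them away from the boundary.
If $\mu=\infty$ we regard $\chi$ as a function of $(t,q')$ and set $q^1_n=q^2_n=0$.
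Let $\bar p$ be the velocity associated in (b) with the segment that joins them, with $\bar p_n=0$ if $\mu=\infty$.

Since $t_1-t_2\geq\frac12$ and $\frac1{16}\leq|t_1|\leq\frac14$, \eqref{xi} gives
\[|\bar p|\leq\tfrac14|t_1|^\beta+2c_0\leq(\tfrac14+Cc_0)|t|^\beta\qquad\textrm{for }t\in[t_2,t_1].\]
For such $t$ we have $\xi(t,q^1,0)\leq\frac12$, because $k|t|^{-2\beta}$ is nonincreasing in $|t|$.
We also have $\xi(t,q^2,0)\leq Cc_0$.
Here $C$ depends only on $s$.
As $\xi^2$ is convex in $q$, we may fix $c_0$ so small that along the segment
\[\xi^2(t,q,\bar p)\leq\tfrac14+(\tfrac14+Cc_0)^2<\tfrac49.\]
By (b), $1=\chi(t_1,q^1)\leq\chi(t_2,q^2)=0$.
This contradiction proves \eqref{claim}.

\vspace{2mm}

{\em Step 5 (propagation along the tube).}
We return to the original variables and take $\alpha_0=\theta/2$.
For $-T/8\leq t\leq-\tau$, let
\[\phi=1-2\theta+2\theta\zeta(16\xi^2)+\alpha_0\Psi(\xi)+2\theta\int_{-T}^t\Bigl(C_2r_T(t')^{-2s}+\frac1{4T}\Bigr)dt'.\]
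This is a barrier for $u$ with core $\{\xi^2\leq\frac18\}\subset\{\xi<\frac38\}$.
By Proposition~\ref{prop-barrier}, we have $H\leq0$ in the core and $\phi\geq\phi\circ\cR$ on $\Sigma_-$.
By \eqref{claim}, $u\leq\phi$ for $t$ near $-T/8$.
Hence $u\leq\phi$ by Lemma~\ref{lem-comp}.
Finally, \eqref{Gamma} gives $\phi\leq1-\theta$ in $\{\xi\leq\frac14\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-osc}]
Fix $\ell\leq\frac18$ with $\ell^{m-\beta_0}\leq\frac14$, and fix $0<\alpha\leq\min\{\alpha_0,s\}$ with $4^{-\alpha}\geq1-\theta/2$.
We require $T_0\leq\alpha_0$.
Let $T_i=\ell^iT_0$.
We construct nested intervals $I_i$ of length $2\cdot4^{-i\alpha}$, with $I_0=[-1,1]$, such that $f\in I_i$ a.e.\ in $\cC_{T_i}$.

Assume that $I_0,\dots,I_i$ are given and that $T_i\geq32\tau$.
Let $\bar f$ be the midpoint of $I_i$, and let $\xi=\xi_{T_i}$.
Define $u=\pm4^{i\alpha}(f-\bar f)$, with the sign chosen so that $u\leq0$ on at least half of $\cP$.
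Its right hand side is bounded by $4^{i\alpha}\leq\alpha_0/T_i$.

Let $-T_i<t<-\tau$.
If $\xi<1$, then $u\leq1$.
If $4^{l-1}\leq\xi<4^l$ with $1\leq l\leq i$, then the point lies in $\cC_{T_{i-l}}$, and so
\[u\leq2\cdot4^{l\alpha}-1\leq1+2\bigl((4\xi)^\alpha-1\bigr)\leq1+\alpha\Psi(\xi).\]
For $l>i$ the same bound follows from $|f|\leq1$.
Thus Lemma~\ref{lem-growth} applies and gives $u\leq1-\theta$ in $\cC_{T_{i+1}}$.
This provides $I_{i+1}$.
Since the sets $\cC_T$ increase with $T$, the proposition follows.
\end{proof}

\section{Regularity in smooth domains}\label{sec-domains}

It remains to show that every small ball is connected to a long tube.

\begin{proof}[Proof of Theorem \ref{thm-lin}]
We may assume $|f|,|g|\leq1$.
Let $z_0=(t_0,x_0,v_0)$, with $t_*<t_0<T_*$, $x_0\in\overline\Omega$, and $|v_0|\leq R$.
It suffices to prove that
\begin{equation}\label{goal}
\osc_{B_\delta(z_0)}f\leq C\delta^\alpha
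\end{equation}
for Euclidean balls, whenever $\delta$ is small in terms of $t_*$ and the structural constants.
We translate time so that $t_0=0$.

\vspace{2mm}

{\em Step 1 (two reference curves).}
In any chart containing $x_0$, the \emph{straight line} is the curve $y(t)=\psi(x_0+tv_0)$.
It solves $\ddot y=F(y,\dot y)$, so \eqref{char} gives
\begin{equation}\label{line}
|Yp|\leq C_1(|q|+|p|).
\end{equation}

If $d(x_0)$ is small, we use the boundary chart centered at the point $\bar x_0\in\partial\Omega$ closest to $x_0$.
The \emph{gliding curve} is the solution of
\[y_n\equiv0,\qquad\ddot y'=F'(y,\dot y),\qquad y'(0)=\psi'(x_0),\qquad\dot y'(0)=D\psi'(x_0)v_0,\]
where primes denote the first $n-1$ components.
It represents a geodesic of $\partial\Omega$.
Let $\kappa(t)=-F_n(y(t),\dot y(t))$; this function and its derivatives have structural bounds.
For the gliding curve, \eqref{char} gives
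\begin{equation}\label{glide}
|Yp+\kappa(t)e_n|\leq C_1(|q|+|p|).
\end{equation}
Here $C_1$ is structural, and we choose $c_1$ so that $|p|\leq c_1$ implies $v\in V$ for short times and near $x_0$.
The gliding curve will only be used when $v_0\cdot\nabla d(x_0)$ is small.

\vspace{2mm}

{\em Step 2 (choice of scales).}
Let $J\geq0$ be the integer with $J<m\leq J+1$, and let $\eps_1=\frac14\min\{1,m-\frac12\}$.
Fix $L$, depending only on $s$, such that
\[L\geq m+8,\qquad L(m-J)>1,\qquad L\eps_1>2m.\]
Define
\[\kappa_{-2}=d(x_0),\qquad\kappa_{-1}=v_0\cdot\nabla d(x_0),\qquad\kappa_i=\frac{\kappa^{(i)}(0)}{i!}\quad(0\leq i<J),\]
and the thresholds $\eta_i=\delta^{L^{-3(i+3)}}$ for $-2\leq i\leq J$.
Let $j$ be the first index in $\{-2,\dots,J-1\}$ with $|\kappa_j|\geq\eta_j$, and let $j=J$ if there is none.
The numbers $\kappa_i$ with $i\geq-1$ are needed only when $d(x_0)<\eta_{-2}$.

We set
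\[\eta=\eta_j,\qquad T_0=\eta^L,\qquad T=\eta^{2L},\qquad\tau=\eta^{L^2}.\]
Then $\eta\leq\delta^{L^{-3(J+3)}}$, and
\begin{equation}\label{tiny}
\delta\leq\tau^L,\qquad|\kappa_i|\leq\tau^L\quad\textrm{for }i<j.
\end{equation}
Below, $o(1)$ denotes quantities that tend to zero as $\delta\to0$, uniformly in $z_0$.

\vspace{2mm}

{\em Step 3 (construction of a tube over $[-T_0,-\tau]$).}
The case $j=-1$, $\kappa_{-1}>0$ is postponed to Step 5.

\emph{Interior points: $j=-2$.}
The straight line, in the interior chart $B_\eta(x_0)$, gives a free tube.

\emph{Outgoing points: $j=-1$ and $\kappa_{-1}<0$.}
The straight line satisfies $\dot y_n\leq-\eta/2$ for $|t|\leq T_0$.
Hence $y_n\geq\eta|t|/2\geq\Gamma^2|t|^{m+1}$ on $[-T_0,0]$, and we have a free tube.

\emph{Contact of high order: $j=J$.}
By \eqref{tiny} and Taylor's formula,
\[|\kappa(t)|\leq J\tau^L+C|t|^J\leq C_1|t|^{m-1}\qquad\textrm{for }\tau\leq|t|\leq T_0.\]
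This is the last condition on $C_1$, which therefore does not depend on $\Gamma$.
The gliding curve gives a flat tube.

\emph{Contact of low order: $0\leq j<J$.}
For $|t|\leq T_0$ we have
\begin{equation}\label{taylor}
\kappa=\kappa_jt^j+O(\tau^L+|t|^{j+1}),\qquad t\dot\kappa=j\kappa_jt^j+O(\tau^L+|t|^{j+1}).
\end{equation}
Since $|\kappa_j|\geq\eta$, the errors are $o(1)|\kappa_jt^j|$ when $\tau\leq|t|\leq T_0$.
In this range, moreover,
\begin{equation}\label{supercrit}
\frac{|\kappa_jt^j|}{|t|^{m-1}}\geq\eta\,T_0^{J-m}\longrightarrow\infty\qquad\textrm{as }\delta\to0.
\end{equation}
There are two possibilities.

If $\kappa_jt^j>0$ for $t<0$, we take the gliding curve, $k=\kappa$, and $\beta=\frac{j+1}2\leq\frac m2$.
By \eqref{taylor} and \eqref{supercrit}, we have $|t\dot k|\leq(j+\frac12)k$ and $k\geq\Gamma|t|^{m-1}$.
So this is a gliding tube.

If $\kappa_jt^j<0$ for $t<0$, which we call the \emph{diffractive case}, we take the straight line.
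Let $(q(t),p(t))$ be the coordinates of $(x_0+tv_0,v_0)$ relative to the gliding curve.
By \eqref{glide}, \eqref{tiny}, \eqref{taylor}, and Gronwall's lemma,
\begin{equation}\label{gronwall}
|q(t)|+|p(t)|\leq C(\tau^L+|t|^{j+1}).
\end{equation}
Using \eqref{glide} once more, the function $P(t)=d(x_0+tv_0)=q_n(t)$ satisfies
\[\ddot P=|\kappa_j||t|^j+O(\tau^L+|t|^{j+1})\quad\textrm{for }t<0,\qquad|P(0)|,|\dot P(0)|\leq\tau^L.\]
Hence, on $[-T_0,-\tau]$,
\[\dot P=-\frac{1+o(1)}{j+1}|\kappa_j||t|^{j+1},\qquad P=\frac{1+o(1)}{(j+1)(j+2)}|\kappa_j||t|^{j+2}.\]
By \eqref{supercrit}, the straight line gives a free tube.

\vspace{2mm}

{\em Step 4 (from the ball to the tube).}
Let $r_0=\tau^{\beta+\eps_1}$, where $\beta$ is the exponent of the tube.
In all cases $m-\beta\geq2\eps_1$, and so $\tau r_0^{-2s}\leq\tau^{2s\eps_1}$.

We apply Lemma~\ref{lem-layer}.
If $j<0$ we use the straight line, for which the hypotheses follow from \eqref{line} and Step 3.
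If $j\geq0$ we use the gliding curve.
This is allowed by \eqref{glide}, because
\begin{equation}\label{kappa-layer}
\tau|\kappa(t)|\leq C\tau^{2\beta}\leq r_0\qquad\textrm{for }|t|\leq2\tau.
\end{equation}
The first inequality follows from \eqref{taylor} for a gliding tube, and from $|\kappa|\leq C$ otherwise.
By \eqref{tiny} we have $|q|+|p|\leq C\tau^L$ in $B_\delta(z_0)$, and thus $B_\delta(z_0)\subset A_0$.

Next we check that $\rho\leq Cr_0$ in $A_1$.
In a gliding tube, the term $2kq_n$ is at most $Cr_0^2$ by \eqref{kappa-layer}.
In the diffractive case, $A_1$ and $\rho$ refer to different curves.
However, by \eqref{gronwall}, for $|t|\leq2\tau$ these curves differ by at most $C\tau$ in velocity and $C\tau^2$ in position, while $r_0\geq\tau^{3/4}$.
In the other cases the bound is immediate.
Therefore
\[\xi_T\leq C\tau^{\eps_1}T^{-m}=C\eta^{L(L\eps_1-2m)}<1\qquad\textrm{in }A_1,\]
that is, $A_1\subset\cC_T$.
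Lemma~\ref{lem-layer} and Proposition~\ref{prop-osc} now give
\begin{equation}\label{final}
\osc_{A_0}f\leq C(T/T_0)^{\alpha_1}+C\tau^{2s\eps_1}\leq C\eta^c,
\end{equation}
with $c>0$ structural.
This implies \eqref{goal}.

\vspace{2mm}

{\em Step 5 (incoming points).}
Assume that $j=-1$ and $\kappa_{-1}\geq\eta$.
Let $z_1=(0,\bar x_0,v_0)$.
The reflected point $\cR z_1$ lies on the boundary and has normal velocity $-\kappa_{-1}\leq-\eta$.
So the argument for outgoing points applies to it, with the same $\eta$ and $\tau$.
The corresponding set $A_0$ contains $B_{\tau^2}(\cR z_1)$.
By \eqref{final} and the boundary condition, the trace of $f$ on $\Sigma\cap B_{\tau^3}(z_1)$ takes values in an interval $[M_-,M_+]\subset[-1,1]$ of length at most $C\eta^c$.

Consider, for $|t|\leq\tau$, the barrier
\[\phi=M_++2\zeta\bigl(4|z-z_1|^2/\tau^6\bigr)+C\tau^{-7}d(x),\]
whose core is $\{|z-z_1|^2\leq\tau^6/2\}$.
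In the core $Yd\geq\eta/2\geq\tau$, while $Y$ and $\cL$ applied to the second term are $O(\tau^{-6})$.
Hence $H\leq0$ if $C$ is large.
Also $f\leq\phi$ on the part of $\Sigma_-$ in the core, so Lemma~\ref{lem-comp} gives $f\leq\phi$.
Since $B_\delta(z_0)\subset B_{2\tau^L}(z_1)$, we get
\[f\leq M_++C\tau^{L-7}\qquad\textrm{in }B_\delta(z_0).\]
In the same way $f\geq M_--C\tau^{L-7}$ there, and \eqref{goal} holds in this case too.
\end{proof}

We can now return to the Boltzmann equation.

\begin{proof}[Proof of Theorem \ref{thm-boltz}]
We make the usual modification of $b$ on $\{\cos\theta<0\}$, which does not change $Q(f,f)$.
Then, by Carleman's representation and the cancellation lemma,
\begin{equation}\label{carleman}
Q(f,f)=\cL f+c_b\bigl(f*_v|\cdot|^\gamma\bigr)f,
\end{equation}
where the kernel of $\cL$ is even in $h$ and satisfies
\[K(t,x,v,h)\asymp|h|^{-n-2s}\int_{w\perp h}f(t,x,v+w)|w|^{\gamma+2s+1}dw.\]
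See \cite{Sil16} and \cite[Section 3]{IS20}.

Under \eqref{cross} and \eqref{hydro}, this kernel is known to satisfy (K1)--(K3) on any ball $V$.
The constants depend only on $V$, $n$, the collision kernel, $\|f\|_{L^\infty}$, and the constants in \eqref{hydro}.
Precisely, (K1) and (K2) are the averaged upper bound and the cone of nondegeneracy of \cite{Sil16}; see also \cite[Section 3]{IS20} and \cite[Section 2.4]{OS}.
The lower bound in (K3) goes back to \cite{ADVW}, and it is condition (1.3) of \cite{IS20}.
The upper bound in (K3) is \cite[Theorem 4.1]{IS20}, localized as in Section 5 there.
Its hypotheses, and condition (1.3), are verified for the Boltzmann kernel in \cite[Section 3]{IS20}.

Since $\gamma\in(-n,1]$, the function $g=c_b(f*_v|\cdot|^\gamma)f$ is bounded for $v\in V$ in terms of the same quantities.
Theorem~\ref{thm-lin} then gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-boltz}]
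By \cite[Theorem 1.1]{OS}, we have $f\leq C(1+t^{-n/2s})$, with $C$ depending only on $n$, the collision kernel, and the constants in \eqref{hydro}.
The weak solutions of \cite{OS} belong to $L^2_{t,x}H^s_{\rm loc}(\R^n)$ and satisfy the identity in Definition~\ref{def-weak}.
So Theorem~\ref{thm-boltz} applies on the time interval $(t_*/2,T_*)$.
\end{proof}

\end{document}
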